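\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\bE{\mathbb E} \def\bN{\mathbb N} \def\bR{\mathbb R}
\def\bT{\mathbb T} \def\bZ{\mathbb Z}
\def\cA{\mathcal A} \def\cC{\mathcal C} \def\cP{\mathcal P}
\def\dist{\mathrm{dist}}

\begin{document}
\title[Critical circle maps and Fourier decay]{Critical circle maps and Fourier decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The invariant measure of a critical circle map without periodic points is singular. We prove that it has polynomial Fourier decay whenever the rotation number is of Roth type, and hence for almost every rotation number. We also show that `Roth type' cannot be weakened to `diophantine'.
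\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Singular conjugacies}

A \emph{critical circle map} is an orientation-preserving $C^3$ homeomorphism $f$ of $\bT=\bR/\bZ$ whose set $\cC$ of critical points is finite and non-empty, and which near each $c\in\cC$ has the form
\begin{equation}\label{nonflat}
f(x)=f(c)+\phi(x)|\phi(x)|^{\ell-1}.
\end{equation}
Here $\ell>1$, and $\phi$ is a $C^3$ local diffeomorphism with $\phi(c)=0$; both may depend on $c$. We allow several critical points, so these maps are also called \emph{multicritical}. The standard examples are the Arnold maps
\begin{equation}\label{Arnold}
x\mapsto x+\omega-\frac{\sin(2\pi x)}{2\pi},
\end{equation}
among which every rotation number occurs.

Suppose that the rotation number $\rho$ of $f$ is irrational. By a theorem of Yoccoz \cite{Yoc1984}, there is an orientation-preserving homeomorphism $h$ of $\bT$ such that
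\[
h(f(x))=h(x)+\rho.
\]
Thus $f$ has a unique invariant probability measure $\mu$, and $\mu(U)$ is the length of $h(U)$ for any arc $U$. The critical points force $h$ to be a singular function.

\begin{thm}[Khanin, 1991; Graczyk--\'Swi\k{a}tek, 1993]
The measure $\mu$ is singular with respect to Lebesgue measure.
\end{thm}

See \cite{Kha1991, GS1993}, or the account in \cite{dFG}. The Hausdorff dimension of $\mu$ is studied in \cite{GS1993, Tru2020}.

A basic problem about a singular measure is to decide whether its Fourier coefficients
\[
\widehat\mu(\xi)=\int_\bT e(-\xi x)\d\mu(x)\qquad(\xi\in\bZ)
\]
tend to zero, in which case it is called a \emph{Rajchman measure}. Salem \cite{Sal1943} posed this problem for Minkowski's question mark function. It was solved by Jordan and Sahlsten \cite{JS2016}, using the method of Kaufman \cite{Kau1980}. Polynomial decay has since been obtained for Patterson--Sullivan measures \cite{BD2017}, and for measures attached to nonlinear expanding maps and iterated function systems \cite{ARW, BS, SS2024}; see the survey \cite{Sah}.

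Those results rely on hyperbolicity. A critical circle map has zero entropy, and for a typical rotation number its geometry is neither bounded nor repeated from one scale to the next. To our knowledge, the analogue of Salem's problem has not been decided for any critical circle map whose rotation number is diophantine. We solve it for almost all rotation numbers. Recall that $\rho$ is of \emph{Roth type} if its continued fraction denominators satisfy
\begin{equation}\label{Roth}
q_{n+1}\ll_\delta q_n^{1+\delta}\qquad\text{for every }\delta>0.
\end{equation}

\begin{thm}\label{MainThm}
Let $f$ be a critical circle map whose rotation number is an irrational of Roth type. Then there exists $\eta>0$ such that
\[
\widehat\mu(\xi)\ll(1+|\xi|)^{-\eta}\qquad(\xi\in\bZ).
\]
\end{thm}

Almost every real number is of Roth type. So is every badly approximable number and, by Roth's theorem, every algebraic irrational.

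\subsection{The arithmetic hypothesis}

An irrational number is \emph{diophantine} if $q_{n+1}\ll q_n^\tau$ for some $\tau$. Our second theorem shows that Theorem \ref{MainThm} needs a diophantine condition, and that an arbitrary one will not do.

\begin{thm}\label{Converse}
Let $f$ be a critical circle map with irrational rotation number $\rho$.
\begin{enumerate}[(i)]
\item If $\mu$ has polynomial Fourier decay, then $\rho$ is diophantine.
\item If $\displaystyle\limsup_{n\to\infty} q_n^{-1}\log q_{n+1}=\infty$, then $\mu$ is not a Rajchman measure.
\end{enumerate}
Moreover, for each $m\in\bN$, there is a critical circle map of class $C^m$ whose rotation number is diophantine and whose invariant measure is not a Rajchman measure.
\end{thm}

\begin{remark}
We do not know whether Theorem \ref{MainThm} extends to all diophantine rotation numbers when $f$ is $C^\infty$ or analytic. We have not computed a value of $\eta$.
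\end{remark}

\subsection{Some consequences}

\begin{cor}
Let $f$ be as in Theorem \ref{MainThm}.
\begin{enumerate}[(i)]
\item If $\tilde h$ is a lift of $h$, then the periodic function $\tilde h(x)-x$ has an absolutely convergent Fourier series.
\item Some convolution power of $\mu$ has a continuous density.
\item If $n_1<n_2<\cdots$ are integers, then $(n_tx)_{t\ge1}$ is uniformly distributed modulo $1$ for $\mu$-almost all $x$. In particular, $\mu$-almost every point is normal to every base.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $\eta<1$. For $\xi\ne0$, the $\xi^{\mathrm{th}}$ Fourier coefficient of $\tilde h(x)-x$ is $\widehat\mu(\xi)/(2\pi i\xi)$, which gives (i). For (ii), take a power exceeding $1/\eta$. For (iii), note that if $b$ is a non-zero integer then
\[
\int_\bT\Big|\frac1T\sum_{t\le T}e(bn_tx)\Big|^2\d\mu(x)\ll T^{-\eta},
\]
and apply the criterion of Davenport, Erd\H os and LeVeque \cite{DEL1963}.
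\end{proof}

\subsection{The new idea}

Bourgain and Dyatlov \cite{BD2017} showed how to bound a Fourier transform by an exponential sum over products of derivatives, and how to estimate this using Bourgain's discretised sum--product theorem \cite{Bou2010}. We finish in the same way. In their setting, the products come from concatenating words in a symbolic coding.

Here we obtain them from the recurrence of the rotation. Since $\mu$ is invariant, we may replace $x$ by $f^j(x)$ in the definition of $\widehat\mu$, and average over any set of $j$. We take $j=j_1+\cdots+j_k$, where $j_r$ runs over small multiples of a continued fraction denominator, and the $k$ denominators are of very different sizes. Each $f^{j_r}$ is then nearly the identity at the scales relevant to $j_1,\ldots,j_{r-1}$, so
\[
Df^{j}(x)\approx Df^{j_1}(x)\cdots Df^{j_k}(x).
\]
It remains to show that the values of each factor do not cluster. By invariance again, this amounts to showing that the derivative of an iterate is seldom close to $1$. That is where the critical point is used, for it makes $1/Df^j$ strongly convex.

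\subsection*{Organisation}

Section \ref{prelims} collects the results that we quote. In Section \ref{estimates}, we prove a relative Frostman estimate, and bound the measure of the set on which $Df^j$ is close to $1$. Theorem \ref{MainThm} is proved in Section \ref{decay}, and Theorem \ref{Converse} in Section \ref{large}.

\subsection*{Notation}

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to the nearest integer. The length of an arc $U$ is $|U|$, and $\bT$ itself counts as an arc. We write $f^j$ for the $j^{\mathrm{th}}$ iterate of $f$, and $D$ for differentiation. The symbol $\bE$ denotes the average over a finite set. Constants, including those implied by $\ll$, $\asymp$ and $O(\cdot)$, may depend on $f$.

\section{Preliminaries}\label{prelims}

Throughout, $f$ is a critical circle map with irrational rotation number $\rho\in(0,1)$, and $c\in\cC$ is fixed.

\subsection{Continued fractions}

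Let $a_n$ and $p_n/q_n$ be the partial quotients and convergents of $\rho$. We use the standard facts
\begin{equation}\label{cf}
q_{n+1}=a_{n+1}q_n+q_{n-1},\qquad q_{n+2}\ge2q_n,\qquad
\frac1{2q_{n+1}}<\|q_n\rho\|<\frac1{q_{n+1}},
\end{equation}
valid for $n\ge1$. Define a metric on $\bT$ by
\[
d(x,y)=\|h(x)-h(y)\|,
\]
and let $B(x,\beta)$ be the closed ball of radius $\beta$ in this metric. It is an arc, and has $\mu$-measure $2\beta$ if $\beta\le1/2$. The map $f$ is an isometry for $d$, and $d(f^jx,x)=\|j\rho\|$. We reserve $\dist$ for the usual distance.

If $q_n\le j<q_{n+1}$, then every point of $\bT$ lies within $2/q_n$ of $i\rho$ for some $0\le i<q_n$. Thus, if $\rho$ is of Roth type and $\delta>0$, then
\begin{equation}\label{dense}
\min_{0\le i<j}d(f^ix,c)\ll_\delta j^{\delta-1}\qquad(x\in\bT,\ j\in\bN).
\end{equation}

\subsection{The real bounds}

For $n\ge1$, let $I_n$ be the closed arc of $\mu$-measure $\|q_n\rho\|$ with endpoints $c$ and $f^{q_n}(c)$. The arcs
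\[
f^j(I_n)\quad(0\le j<q_{n+1}),\qquad f^j(I_{n+1})\quad(0\le j<q_n)
\]
cover $\bT$ and have disjoint interiors. They are respectively the \emph{long} and \emph{short atoms} of the \emph{dynamical partition} $\cP_n$. A short atom of $\cP_n$ is a long atom of $\cP_{n+1}$. A long atom of $\cP_n$ is a union of $a_{n+2}$ long atoms of $\cP_{n+1}$, together with a short one at one end.

The following is due to Herman, \'Swi\k{a}tek and Yoccoz. See \cite[\S\S3--4]{dFdM1999} for one critical point, and \cite[\S\S3--4]{EdF2018} or \cite{dFG} for the general case.

\begin{lemma}[Real bounds]\label{real}
There exists $C>1$ such that the following hold for all $n\ge1$.
\begin{enumerate}[(i)]
\item If $\Delta$ and $\Delta'$ are adjacent atoms of $\cP_n$, then $|\Delta|\le C|\Delta'|$.
\item Let $\Delta$ be a long atom of $\cP_n$, put $a=a_{n+2}$, and let $\Delta_0,\ldots,\Delta_a$ be the atoms of $\cP_{n+1}$ in $\Delta$, listed in order. Then there is a set $E\subseteq\{0,\ldots,a\}$ with at most $C$ elements, containing $0$ and $a$, such that
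\[
C^{-1}\le(1+\dist(i,E))^2\,\frac{|\Delta_i|}{|\Delta|}\le C\qquad(0\le i\le a).
\]
\end{enumerate}
\end{lemma}

In part (ii) we have $1+\dist(i,E)\le a$. It follows by iteration and \eqref{cf} that if $1\le n\le m$, and an atom $\Delta'$ of $\cP_m$ lies in an atom $\Delta$ of $\cP_n$, then
\begin{equation}\label{lower}
\frac{|\Delta'|}{|\Delta|}\ge C^{n-m}(a_{n+2}\cdots a_{m+1})^{-2}\ge C^{n-m}\Big(\frac{q_{n+1}}{q_{m+1}}\Big)^2.
\end{equation}

\subsection{The Schwarzian derivative}

If $g$ is $C^3$ and $Dg>0$, then its \emph{Schwarzian derivative} is
\[
Sg=v''-\tfrac12(v')^2,\qquad\text{where } v=\log Dg.
\]
It obeys the chain rule $S(g_1\circ g_2)=(Sg_1\circ g_2)(Dg_2)^2+Sg_2$, see \cite{dMvS1993}. Statements about $Sf^j$ always refer to points at which $Df^j\ne0$. From \eqref{nonflat}, we have
\begin{equation}\label{nonlin}
|D\log Df(x)|\ll\dist(x,\cC)^{-1},
\end{equation}
and near each critical point
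\begin{equation}\label{Sf}
Sf(x)\sim-\frac{\ell^2-1}{2\,\dist(x,\cC)^2}.
\end{equation}
In particular, the function $Sf$ is bounded above. The next lemma is the negative Schwarzian property from \cite[\S4]{EdFG2018}.

\begin{lemma}\label{negative}
If $n$ is sufficiently large, then $Sf^j<0$ on $I_n$ for $1\le j\le q_{n+1}$, and $Sf^j<0$ on $I_{n+1}$ for $1\le j\le q_n$.
\end{lemma}

\begin{cor}\label{Schwarz}
There exist $K,c_0>0$ and a neighbourhood $V$ of $c$ such that if $0\le i<j$ and $f^ix\in V$ then
\[
Sf^j(x)\le K-c_0\Big(\frac{Df^i(x)}{\dist(f^ix,c)}\Big)^2.
\]
\end{cor}

\begin{proof}
Fix $n$ as in Lemma \ref{negative}, and put $Y=I_n\cup I_{n+1}$ and $q=q_{n+1}$. As $Sf$ is bounded above, the chain rule provides $K>0$ such that
\begin{equation}\label{short}
Sf^j\le K\quad\text{and}\quad Sf^j\le Sf+K\qquad(1\le j\le q).
\end{equation}
The arcs $f^{q_{n+1}}(I_n)$ and $f^{q_n}(I_{n+1})$ lie in $Y$. An orbit segment starting at $y\in Y$ can therefore be split into segments to which Lemma \ref{negative} applies. Keeping only the first of them, we find for each $j\ge1$ that
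\begin{equation}\label{first}
Sf^j(y)\le Sf^{j'}(y)<0\qquad\text{for some }1\le j'\le q.
\end{equation}
Every orbit enters $Y$ within $q$ steps, so \eqref{short} and \eqref{first} give $Sf^i\le K$ on $\bT$ for all $i\ge0$. Together with \eqref{Sf}, they also give
\[
Sf^j(y)\le Sf(y)+K\le-c_0\,\dist(y,c)^{-2}\qquad(j\ge1)
\]
for $y$ in a small neighbourhood $V\subseteq Y$ of $c$. Now apply the chain rule to $f^j=f^{j-i}\circ f^i$.
\end{proof}

\subsection{Exponential sums}

We require the following consequence of the discretised sum--product theorem. It is a special case of \cite[Proposition 3.2]{BD2017}.

\begin{lemma}[Bourgain; Bourgain--Dyatlov]\label{SumProduct}
For every $\gamma>0$, there exist $k\in\bN$ and $\eps\in(0,1)$ with the following property. Let $t\in\bR$ with $|t|\ge1$, and let $\nu_1,\ldots,\nu_k$ be Borel probability measures on $[1,2]$ such that
\[
(\nu_r\times\nu_r)\{(\zeta,\zeta'):|\zeta-\zeta'|\le\sigma\}\le2\sigma^\gamma
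\qquad(1\le r\le k,\ |t|^{-1}\le\sigma\le|t|^{-\eps}).
\]
Then
\[
\int e(t\zeta_1\cdots\zeta_k)\d\nu_1(\zeta_1)\cdots\d\nu_k(\zeta_k)\ll_\gamma|t|^{-\eps}.
\]
\end{lemma}

\section{Some measure estimates}\label{estimates}

In this section and the next, we assume that $\rho$ is of Roth type.

\subsection{A relative Frostman estimate}

\begin{lemma}\label{Frostman}
There exists $s\in(0,1)$ such that if $\delta\in(0,1)$ and $U\subseteq W$ are arcs of positive length then
\[
\mu(U)\ll_\delta\Big(\frac{|U|}{|W|}\Big)^s\mu(W)^{1-\delta}.
\]
\end{lemma}

\begin{proof}
We may assume that the arcs are closed. Let $n\ge2$ be least such that $W$ contains an atom of $\cP_n$, and let $m\ge2$ be least such that $U$ contains an atom $\Delta'$ of $\cP_m$. Then $m\ge n$. If $m=2$, then $|U|\gg1$ and the bound is trivial, so suppose that $m>2$. Then $U$ is covered by two atoms of $\cP_{m-1}$, and \eqref{cf} gives
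\begin{equation}\label{masses}
\mu(U)\ll q_m^{-1},\qquad\mu(W)\gg q_{n+2}^{-1}.
\end{equation}

Let $\Delta$ be the atom of $\cP_{n-1}$ containing $\Delta'$. We have $|\Delta|\gg|W|$. This is trivial if $n=2$. Otherwise $W$ is covered by $\Delta$ and an adjacent atom, and it follows from Lemma \ref{real}(i). Since $q_{m+1}/q_n\ge2^{(m-n)/2}$, we deduce from \eqref{lower} that
\begin{equation}\label{lengths}
\frac{|U|}{|W|}\gg\frac{|\Delta'|}{|\Delta|}\gg C^{n-m}\Big(\frac{q_n}{q_{m+1}}\Big)^2\ge\Big(\frac{q_n}{q_{m+1}}\Big)^b,
\end{equation}
where $b=2+2\log_2C$.

By \eqref{Roth}, we have $q_m\gg_\delta q_{m+1}^{1-\delta/2}$ and $q_n\gg_\delta q_{n+2}^{1-\delta/2}$. Combining these with \eqref{masses} and \eqref{lengths} yields
\[
\mu(U)\ll_\delta\Big(\frac{q_n}{q_{m+1}}\cdot\frac1{q_n}\Big)^{1-\delta/2}
\ll_\delta\Big(\frac{|U|}{|W|}\Big)^{1/(2b)}\mu(W)^{(1-\delta/2)^2}.
\]
The lemma follows with $s=1/(2b)$.
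\end{proof}

We fix this value of $s$, and put $\kappa=s/4$. Taking $W=\bT$, we see that
\begin{equation}\label{Holder}
|U|\gg\mu(U)^{1/s}
\end{equation}
for every arc $U$.

\subsection{The derivative of an iterate}

\begin{prop}\label{key}
Let $\delta>0$, let $j\in\bN$, and let $1/j\le\sigma\le1$. Then
\[
\mu\{x\in\bT:|Df^j(x)-1|\le\sigma\}\ll_\delta j^{2\delta}\sigma^\kappa.
\]
\end{prop}

\begin{proof}
We may assume that $\delta<1/2$, that $\sigma\le1/8$, and that $j$ is large in terms of $\delta$. The map $f^j$ has $O(j)$ critical points. By removing $O(j)$ points from $\bT$, we can therefore split it into open arcs $U$ on which $Df^j>0$ and for which
\[
|U|\le1/j,\qquad\mu(U)\le1/j.
\]
It suffices to show that each of these contributes $O_\delta(j^{2\delta-1}\sigma^\kappa)$.

Fix such an arc $U$, and regard it as a real interval with left endpoint $x_0$. By \eqref{dense}, there exist $0\le i<j$ and an arc $W$ containing both $c$ and $f^i(U)$ such that
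\[
\mu(W)\ll_\delta j^{\delta-1}.
\]
Let $K,c_0,V$ be as in Corollary \ref{Schwarz}. As $j$ is large, we have $W\subseteq V$. Put
\[
w(x)=\frac{\exp(K(x-x_0)^2)}{Df^j(x)}\qquad(x\in U).
\]
With $v=\log Df^j$, we compute that
\begin{align*}
\frac{w''}w&=2K-v''+(2K(x-x_0)-v')^2\\
&\ge2K-v''+\tfrac12(v')^2-4K^2(x-x_0)^2\ \ge\ K-Sf^j,
\end{align*}
since $4K(x-x_0)^2\le4K/j^2\le1$. Corollary \ref{Schwarz} now gives
\begin{equation}\label{convex}
w''\ge c_0\,w\,\frac{(Df^i)^2}{|W|^2}\qquad\text{on }U.
\end{equation}
In particular, the function $w$ is convex.

As $\sigma\ge1/j$ and $j$ is large, the numerator of $w$ lies in $[1,1+\sigma]$. Hence $|Df^j(x)-1|\le\sigma$ implies $|w(x)-1|\le4\sigma$. By convexity, the latter inequality defines a union of at most two intervals. Let $J$ be one of them. We may assume that $|J|>0$, since $\mu$ has no atoms. Remove an interval of length $\sigma^{1/2}|J|$ from each end of $J$, and call the remainder $J'$. By Lemma \ref{Frostman},
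\begin{equation}\label{ends}
\mu(J\setminus J')\ll_\delta\sigma^{s/2}\mu(U)^{1-\delta}\le\sigma^{s/2}j^{\delta-1}.
\end{equation}

The convex function $w$ varies by at most $8\sigma$ on $J$, so $|w'|\le8\sigma^{1/2}/|J|$ on $J'$. We also have $w\ge1/2$ there. Cauchy's inequality and \eqref{convex} therefore give
\[
|f^i(J')|^2\le|J|\int_{J'}(Df^i)^2\d x\ll|W|^2|J|\int_{J'}w''\d x\ll\sigma^{1/2}|W|^2.
\]
Using the invariance of $\mu$, and Lemma \ref{Frostman} once more, we obtain
\[
\mu(J')=\mu(f^i(J'))\ll_\delta\sigma^{s/4}\mu(W)^{1-\delta}\ll_\delta\sigma^\kappa j^{2\delta-1}.
\]
Together with \eqref{ends}, this completes the proof.
\end{proof}

\section{Polynomial Fourier decay}\label{decay}

In this section, we prove Theorem \ref{MainThm}.

\subsection{Choice of parameters}

Let $k$ and $\eps$ be given by Lemma \ref{SumProduct} with $\gamma=\kappa/8$. Fix an integer $A\ge8+4/s$, and put
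\[
L=A(3A)^k,\qquad\theta=\frac1{2+L/s}.
\]
These constants depend only on $f$. Let $\xi\in\bZ$ with $|\xi|$ large, and put
\[
\Lambda=\lfloor|\xi|^\theta\rfloor,\qquad Q_0=\Lambda.
\]
For $r=1,\ldots,k$ in turn, use \eqref{Roth} to choose a continued fraction denominator $u_r$ of $\rho$ with $Q_{r-1}^A\le u_r\le Q_{r-1}^{2A}$, and define
\[
Q_r=\Lambda u_r,\qquad\cA_r=\{u_r,2u_r,\ldots,\Lambda u_r\}.
\]
Finally, put $M=Q_k^A$ and $\beta_r=Q_r^{2-A}$. Since $Q_r\le Q_{r-1}^{3A}$, we have
\begin{equation}\label{sizes}
Q_k\le M\le\Lambda^L,\qquad\Lambda^2M^{1/s}\le|\xi|.
\end{equation}
Moreover, by \eqref{cf},
\begin{equation}\label{return}
\|j\rho\|\le\Lambda/u_r\le Q_{r-1}^{1-A}\qquad(j\in\cA_r).
\end{equation}
The invariance of $\mu$ gives
\begin{equation}\label{average}
\widehat\mu(\xi)=\bE_{j_1\in\cA_1}\cdots\bE_{j_k\in\cA_k}\int_\bT e(-\xi f^{j_1+\cdots+j_k}(y))\d\mu(y).
\end{equation}

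\subsection{Good points}

Write $P_r(x,\sigma)$ for the proportion of pairs $(j,j')\in\cA_r^2$ such that
\begin{equation}\label{collision}
|Df^j(x)-Df^{j'}(x)|\le\sigma Df^{j'}(x).
\end{equation}
Let $\Sigma$ be the set of integer powers of $2$ in $[\Lambda^{-1},2\Lambda^{-\eps/2}]$. We call $x\in\bT$ \emph{good} if, for each $r=1,\ldots,k$:
\begin{enumerate}[(a)]
\item $d(f^ix,\cC)\ge2Q_r^{-2}$ for $0\le i<Q_r$;
\item $|B(f^ix,\beta_r)|\le\beta_r^{1/2}$ for $0\le i<Q_r$;
\item $P_r(x,\sigma)\le\sigma^{\kappa/4}$ for all $\sigma\in\Sigma$.
\end{enumerate}

\begin{lemma}\label{good}
The set of points that are not good has $\mu$-measure $O(\Lambda^{-\eps\kappa/8})$.
\end{lemma}

\begin{proof}
Fix $r$. By invariance, condition (a) fails on a set of measure $O(Q_r^{-1})$. Fubini's theorem gives
\[
\int_\bT|B(y,\beta_r)|\d\mu(y)=\int_\bT\mu(B(z,\beta_r))\d z=2\beta_r.
\]
By Markov's inequality and invariance, condition (b) therefore fails on a set of measure at most $2Q_r\beta_r^{1/2}\le2Q_r^{-1}$. Both of these measures are $O(\Lambda^{-1})$.

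Now let $\sigma\in\Sigma$, and let $j,j'\in\cA_r$ be distinct. Outside a finite set of $x$, the inequality \eqref{collision} and the chain rule imply that
\[
|Df^{|j-j'|}(y)-1|\le2\sigma,\qquad\text{where } y=f^{\min\{j,j'\}}(x).
\]
As $1/\sigma\le\Lambda\le|j-j'|\le\Lambda^L$, Proposition \ref{key} applies. Allowing also for the pairs with $j=j'$, we obtain
\[
\int_\bT P_r(x,\sigma)\d\mu(x)\ll_\delta\Lambda^{-1}+\Lambda^{2L\delta}\sigma^\kappa.
\]
Choose $\delta=\eps\kappa/(8L)$, so that $\Lambda^{2L\delta}=\Lambda^{\eps\kappa/4}\ll\sigma^{-\kappa/2}$. The integral is then $O(\sigma^{\kappa/2})$. By Markov's inequality, condition (c) fails on a set of measure
\[
\ll\sum_{\sigma\in\Sigma}\sigma^{\kappa/4}\ll\Lambda^{-\eps\kappa/8}.\qedhere
\]
\end{proof}

\subsection{Factorising the derivative}

Partition $\bT$ into $M$ arcs of $\mu$-measure $1/M$, which we call \emph{cells}.

\begin{lemma}\label{factor}
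Let $J$ be a cell containing a good point $x$. Let $j_r\in\cA_r$ for $1\le r\le k$, and put $j=j_1+\cdots+j_k$. Then
\begin{equation}\label{product}
Df^j(y)=(1+O(\Lambda^{-2}))\prod_{r=1}^kDf^{j_r}(x)\qquad(y\in J).
\end{equation}
Further, we have $\log Df^{j_r}(x)\ll\log\Lambda$ for each $r$.
\end{lemma}

\begin{proof}
For $0\le i<Q_r$, consider the arc $f^i(B(x,\beta_r))=B(f^ix,\beta_r)$. By (b), its length is at most $\beta_r^{1/2}$. By (a), its points are at $d$-distance at least $Q_r^{-2}$ from $\cC$, so by \eqref{Holder} their usual distance from $\cC$ is $\gg Q_r^{-2/s}$. Summing \eqref{nonlin} along the orbit, we find that if $z\in B(x,\beta_r)$ then
\begin{equation}\label{distortion}
|\log Df^{j_r}(z)-\log Df^{j_r}(x)|\ll Q_r^{1+2/s}\beta_r^{1/2}=Q_r^{2+2/s-A/2}\le\Lambda^{-2}.
\end{equation}

Let $y\in J$, and put $z_r=f^{j_{r+1}+\cdots+j_k}(y)$, with $z_k=y$. By \eqref{return},
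\[
d(z_r,x)\le kQ_r^{1-A}+M^{-1}\le\beta_r.
\]
As $Df^j(y)=\prod_rDf^{j_r}(z_r)$, the formula \eqref{product} follows from \eqref{distortion}.

It also follows from \eqref{distortion} that
\[
Df^{j_r}(x)\asymp\frac{|B(f^{j_r}x,\beta_r)|}{|B(x,\beta_r)|}.
\]
Both lengths are at most $1$, and are $\gg\Lambda^{-L/s}$ by \eqref{Holder} and \eqref{sizes}. This proves the final assertion.
\end{proof}

\subsection{The contribution of a cell}

Fix a cell $J$ containing a good point $x$. Split each $\cA_r$ into classes of the form
\[
\cA_r'=\{j\in\cA_r:Z_r\le Df^j(x)<2Z_r\},
\]
where $Z_r$ is an integer power of $2$. Call a class \emph{heavy} if it has at least $\Lambda^{1-\eps\kappa/32}$ elements.

\begin{lemma}\label{cell}
If $\cA_1',\ldots,\cA_k'$ are heavy classes, then
\[
\bE_{j_1\in\cA_1'}\cdots\bE_{j_k\in\cA_k'}\int_Je(-\xi f^{j_1+\cdots+j_k}(y))\d\mu(y)
\ll(\Lambda^{-s/8}+\Lambda^{-\eps/4})\mu(J).
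\]
\end{lemma}

\begin{proof}
We abbreviate the multiple average to $\bE$, and write
\[
j=j_1+\cdots+j_k,\qquad Z=Z_1\cdots Z_k,\qquad\zeta_r=Df^{j_r}(x)/Z_r.
\]
Under this average, the variables $\zeta_1,\ldots,\zeta_k\in[1,2)$ are independent. Let $\nu_r$ be the distribution of $\zeta_r$. If $\Lambda^{-1}\le\sigma\le\Lambda^{-\eps/2}$, then $[\sigma,2\sigma]$ meets $\Sigma$, so condition (c) and heaviness give
\begin{equation}\label{spread}
(\nu_r\times\nu_r)\{|\zeta-\zeta'|\le\sigma\}\le\Lambda^{\eps\kappa/16}(2\sigma)^{\kappa/4}\le2\sigma^{\kappa/8}.
\end{equation}

By \eqref{product}, we have $Z|J|\asymp|f^j(J)|$. The arc $f^j(J)$ has measure $1/M$, so \eqref{Holder} yields
\[
M^{-1/s}\ll Z|J|\ll1.
\]
Put $\lambda=\Lambda/(|\xi|Z)$. In view of \eqref{sizes}, we have
\[
\Lambda\ll|J|/\lambda\ll|\xi|.
\]
We may thus split $J$ into $O(|\xi|)$ arcs $U$ with $\lambda/2\le|U|\le\lambda$. Those with $\mu(U)<|\xi|^{-2}\mu(J)$ contribute $O(|\xi|^{-1}\mu(J))$ in total, which is acceptable.

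Let $U$ be one of the other arcs, so that $\mu(U)\ge|\xi|^{-3}$. Let $\mu_U$ be the restriction of $\mu$ to $U$, normalised to have mass $1$. We regard $U$ as a real interval, and replace $f$ by a lift. By Cauchy's inequality,
\begin{equation}\label{Cauchy}
\Big|\bE\int e(-\xi f^j(y))\d\mu_U(y)\Big|^2\le\iint F(y,y')\d\mu_U(y)\d\mu_U(y'),
\end{equation}
where
\[
F(y,y')=\bE\,e\big(\xi(f^j(y')-f^j(y))\big).
\]

Put $t=\xi Z(y'-y)$, so that $|t|\le\Lambda$. For each $y$, the condition $|t|\le\Lambda^{1/2}$ confines $y'$ to an arc of length at most $4\Lambda^{-1/2}|U|$. By Lemma \ref{Frostman} with $\delta=\theta s/12$, such pairs have $(\mu_U\times\mu_U)$-measure
\[
\ll\Lambda^{-s/2}\mu(U)^{-\delta}\le\Lambda^{-s/2}|\xi|^{\theta s/4}\ll\Lambda^{-s/4}.
\]
For these pairs we use $|F|\le1$.

Suppose instead that $\Lambda^{1/2}<|t|\le\Lambda$. The mean value theorem and \eqref{product} give
\[
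\xi(f^j(y')-f^j(y))=t\zeta_1\cdots\zeta_k+O(\Lambda^{-1}).
\]
Since $[|t|^{-1},|t|^{-\eps}]\subseteq[\Lambda^{-1},\Lambda^{-\eps/2}]$, the hypothesis of Lemma \ref{SumProduct} is supplied by \eqref{spread}. Hence
\[
F(y,y')\ll|t|^{-\eps}+\Lambda^{-1}\ll\Lambda^{-\eps/2}.
\]

The right-hand side of \eqref{Cauchy} is therefore $O(\Lambda^{-s/4}+\Lambda^{-\eps/2})$. To finish, take square roots, multiply by $\mu(U)$, and sum over $U$.
\end{proof}

\subsection{Completion of the proof}

Split the integral in \eqref{average} into cells. By Lemma \ref{good}, the cells containing no good point have total measure $O(\Lambda^{-\eps\kappa/8})$. In every other cell, choose a good point and form the classes as above. By Lemma \ref{factor}, each $\cA_r$ has $O(\log\Lambda)$ non-empty classes. The tuples $(j_1,\ldots,j_k)$ with some entry outside the heavy classes thus make up a proportion $O(\Lambda^{-\eps\kappa/32}\log\Lambda)$. The remaining tuples are partitioned into products of heavy classes, to which Lemma \ref{cell} applies. We conclude that
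\[
\widehat\mu(\xi)\ll\Lambda^{-\eps\kappa/8}+\Lambda^{-\eps\kappa/32}\log\Lambda+\Lambda^{-s/8}+\Lambda^{-\eps/4}\ll\Lambda^{-\eps\kappa/33}.
\]
This proves Theorem \ref{MainThm}, with $\eta=\theta\eps\kappa/33$. \qed

\section{Large partial quotients}\label{large}

In this section, we prove Theorem \ref{Converse}. The rotation number is now an arbitrary irrational. The point is that a large partial quotient concentrates a fixed share of $\mu$ on a few very short arcs.

\begin{lemma}\label{cluster}
There exists $c_1\in(0,1)$ with the following property. If $n\ge2$ and $a_{n+1}$ is sufficiently large, then there are arcs $J_1,\ldots,J_{q_n}$ such that
\[
|J_i|\ll1/a_{n+1},\qquad\mu(J_i)\ge c_1/q_n,\qquad
\dist(J_i,J_{i'})\gg C^{-n}q_n^{-2}\quad(i\ne i').
\]
\end{lemma}

\begin{proof}
Put $a=a_{n+1}$, and apply Lemma \ref{real}(ii) to one of the $q_n$ long atoms $\Delta$ of $\cP_{n-1}$. Some two consecutive elements of $E$ differ by at least $a/C$. Let $J$ be the union of the atoms $\Delta_i$ whose indices lie in the middle third of this gap. There are $\asymp a$ of them, each of length $O(a^{-2})$ and of measure $\|q_n\rho\|\asymp1/(aq_n)$. This gives the first two bounds. The arc $J$ is separated from the endpoints of $\Delta$ by $\Delta_0$ and $\Delta_a$. These have length $\gg|\Delta|$, and $|\Delta|\gg C^{-n}q_n^{-2}$ by \eqref{lower}.
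\end{proof}

By Weyl's criterion, if $\nu$ is a Rajchman probability measure on $\bT$ and $0<\sigma<1/2$, then
\begin{equation}\label{Weyl}
\nu\{x:\|\xi x\|\le\sigma\}\to2\sigma\qquad(\xi\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Converse}]
(i) Suppose that $\widehat\mu(\xi)\ll(1+|\xi|)^{-\eta}$, where $0<\eta<1$. Majorising the indicator function of an arc $U$ by a multiple of a Fej\'er kernel gives $\mu(U)\ll|U|^\eta$. Lemma \ref{cluster} then yields $a_{n+1}\ll q_n^{1/\eta}$, so $\rho$ is diophantine.

\medskip

(ii) Along a subsequence of $n$, there are integers $N_n\to\infty$ such that $N_n^{q_n}=o(a_{n+1})$. Choose points $x_i\in J_i$. By Dirichlet's theorem on simultaneous approximation, there is a positive integer $\xi_n\le N_n^{q_n}$ such that $\|\xi_nx_i\|\le1/N_n$ for all $i$. Then $\|\xi_nx\|=o(1)$ uniformly on $\bigcup_iJ_i$, a set of measure at least $c_1$. As $\mu$ has no atoms, this forces $\xi_n\to\infty$. Thus \eqref{Weyl} fails for $\nu=\mu$ and $\sigma=c_1/4$.

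\medskip

For the final assertion, we may assume that $m\ge4$. Define $\rho$ by $a_1=2$ and $a_{n+1}=q_n^{3m+2}$. This number is diophantine. Let $f$ be a map \eqref{Arnold} with rotation number $\rho$. Since $q_n$ grows faster than exponentially, the arcs of Lemma \ref{cluster} are more than $q_n^{-3}$ apart when $n$ is large.

We choose integers $n_1<n_2<\cdots$ and smooth functions $\psi_1,\psi_2,\ldots$ on $\bT$ inductively. At step $l$, take $n=n_l$ large, put $\xi_l=q_n^{3m+1}$, and choose points $x_i\in J_i$. Let $\psi_l$ be a sum of bump functions, centred at the $x_i$, of width $q_n^{-3}$ and height at most $1/\xi_l$, such that
\[
\xi_l\big(x_i+\psi_1(x_i)+\cdots+\psi_l(x_i)\big)\in\bZ\qquad(1\le i\le q_n).
\]
The $C^m$ norm of $\psi_l$ is $O_m(q_n^{3m}/\xi_l)=O_m(1/q_n)$. We may therefore arrange for these norms to have sum less than $1/2$, and then
\[
\Phi(x)=x+\sum_{l\ge1}\psi_l(x)
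\]
is a $C^m$ diffeomorphism of $\bT$. On the arcs used at step $l$, we have
\[
\|\xi_l\Phi(x)\|\ll\frac{\xi_l}{a_{n_l+1}}+\sum_{l'>l}\frac{\xi_l}{\xi_{l'}}=o(1)\qquad(l\to\infty).
\]
Hence \eqref{Weyl} fails for $\nu=\Phi_*\mu$ and $\sigma=c_1/4$.

The measure $\Phi_*\mu$ is the invariant measure of $g=\Phi\circ f\circ\Phi^{-1}$, which is of class $C^m$ and has rotation number $\rho$. It remains to check \eqref{nonflat} for $g$. Near its only critical point $0$, we have $f=f(0)+\phi^3$ with $\phi$ an analytic local diffeomorphism. Also $\Phi(f(0)+y)=\Phi(f(0))+yG(y)$, where $G$ is positive and of class $C^{m-1}$. Thus $g$ has the form \eqref{nonflat} near $\Phi(0)$, with $\ell=3$ and with the $C^3$ local diffeomorphism $(\phi\cdot G(\phi^3)^{1/3})\circ\Phi^{-1}$.
\end{proof}

\end{document}
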